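\documentclass[leqno,11pt]{amsart}
\usepackage[margin=80pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\g}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pc}{^{\wedge}_p}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
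\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title{Maps between classifying spaces come in finitely many linear families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ and $H$ be compact connected Lie groups. We prove that the homomorphisms of maximal tori induced by maps $BG\to BH$ form a finite union of cosets, and that for each $G$ an algorithm computes these cosets from $H$. The first statement also holds for $p$-local compact groups. The method is to compare a $p$-local compact group with the fixed points of its unstable Adams operations.
\end{abstract}

\maketitle

E.~M. Friedlander and G. Mislin \cite{FM} approximated classifying spaces of compact Lie groups by classifying spaces of finite groups. A. Gonz\'alez \cite{Go1} carried this idea over to the $p$-local compact groups of C. Broto, R. Levi and B. Oliver \cite{BLO}, using fixed points of unstable Adams operations. In \cite{Go2} he went on to describe their cohomology and the maps into them from $p$-toral groups. Here we apply such approximations to the problem from which the subject grew, that of maps between arbitrary classifying spaces.

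Let $G$ and $H$ be compact connected Lie groups, with maximal tori $\TT$, $\TT'$ and Weyl groups $W$, $W'$. The restriction to $B\TT$ of a map $BG\to BH$ is induced by a homomorphism $\theta:\TT\to\TT'$, unique up to the action of $W'$ \cite{No}. Knowing $\theta$ is the same as knowing the map in rational cohomology. We call $\theta$ \emph{realizable} if it arises in this way. A realizable $\theta$ is \emph{admissible}: for each $w\in W$ there is $w'\in W'$ with $\theta w=w'\theta$.

J.~F. Adams and Z. Mahmud \cite{AM} proved in 1976 that admissibility is also sufficient after inverting finitely many primes. Integrally it is not, and this leaves the problem of finding the realizable homomorphisms. S. Jackowski, J. McClure and B. Oliver \cite{JMO1} solved it for $G=H$ simple. In that case they are $0$ and the multiples $k\alpha$, where $k$ is prime to $|W|$ and $\alpha$ comes from an automorphism of $G$. Their obstruction theory applies to any single $\theta$, and it has been evaluated in further special cases, see \cite{JMO2} and \cite{LZ}. We know of no earlier description of the set of realizable homomorphisms for general $G$ and $H$.

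Call the identity component of the fixed set in $\TT$ of a subgroup of $W$ a \emph{flat}. A \emph{relation} of $\theta$ is an identity
$$\theta w|_U=w'\theta|_U,\qquad U\text{ a flat},\quad w\in W,\quad w'\in W'.$$
Let $V(\theta)\le\Hom(\TT,\TT')$ be the group of homomorphisms that satisfy all the relations of $\theta$. Only finitely many groups occur as $V(\theta)$. Our main results are the next two, which are proved as Theorems \ref{cosets} and \ref{algorithm}.

\begin{thml}\label{A}
For every compact connected Lie group $G$ there is an integer $N\ge1$ with the following property. If $H$ is a compact connected Lie group and $\theta:\TT\to\TT'$ is realizable, then so is every element of $\theta+N\cdot V(\theta)$. In particular, the realizable homomorphisms form a finite union of cosets of subgroups of $\Hom(\TT,\TT')$.
\end{thml}

\begin{thml}\label{B}
For every compact connected Lie group $G$ there is an algorithm which, given $H$, computes these cosets. In particular, it is decidable whether a list of weights of $G$ is the list of Chern roots of a complex vector bundle over $BG$.
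\end{thml}

The algorithm depends on $G$ through a finite table. We make no claim about its efficiency, and we do not obtain a closed formula for the cosets. Extension problems between finite complexes are undecidable in general \cite{CKMVW}. Those with target a rational $H$-space are decidable \cite{Ma}, but that result does not apply to the infinite dimensional source $BG$.

Theorem \ref{A} comes from a statement about $p$-local compact groups, for which realizability and $V(\theta)$ are defined in the same way. The following two results are Theorems \ref{deform} and \ref{lift}. In the second, $\LL_i$ is the finite category of fixed points of an unstable Adams operation of degree $1+p^i$, as constructed in \S\ref{finite}.

\begin{thml}\label{C}
For every $p$-local compact group $\g$ there is $n\ge1$ with the following property. If $\g'$ is a $p$-local compact group and $\theta$ is realized by a map $B\g\to B\g'$, then so is every element of $\theta+p^nV(\theta)$. Moreover, the spaces of maps lying over the different $\theta$ fall into finitely many homotopy types.
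\end{thml}

\begin{thml}\label{D}
Given $\g$ and $\g'$, there is $c\geq 0$ such that, for all $i\ge n$ and every map $f:|\LL_{i+c}|\to B\g'$, the restriction of $f$ to $|\LL_i|$ extends up to homotopy over $B\g$.
\end{thml}

The existence of unstable Adams operations, due to F. Junod, R. Levi and A. Libman \cite{JLL}, is the case of Theorem \ref{C} in which one deforms the identity by scalars. Theorem \ref{D} is a homotopical counterpart of the fact that irreducible representations of a finite Chevalley group in the defining characteristic extend to the algebraic group.

Two ideas are borrowed. The description of a linking system as an extension of a finite category by tori is that of Levi and Libman \cite{LL}, who used it to study Adams operations. What we add is to push this extension out along $\theta$, and to show that any map lying over $\theta$ factors through the pushout. The idea of treating a $p$-completion as the $\Z_p$-points of a polynomial model appears in work of T. Ekedahl \cite{Ek}. We use a version of it based on a theorem of E. Curtis \cite{Cu}.

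Section 1 collects the results that we quote. Section 2 constructs the finite subcategories and the pushout, and Section 3 deduces Theorems \ref{C} and \ref{D}. Compact Lie groups are treated in Section 4.

\section{Background on $p$-local compact groups}

We follow the definitions of \cite{BLO}, which are reviewed in \cite[\S1]{Go1}. Throughout, $\g=(S,\F,\LL)$ is a $p$-local compact group, $T$ is the maximal torus of $S$, and $W=\Aut_\F(T)$, a finite group. The same letters with primes refer to a second group $\g'$. Tori are written additively, $T[p^j]$ is the $p^j$-torsion, and $T[p^\infty]=T$. The maximal torus of a subgroup $P\le S$ is denoted $T_P$.

\subsection{Fusion systems and the maximal torus}

A \emph{flat} of $T$ is the largest divisible subgroup of $T^X$, for some $X\le W$. For $A\le T$, let $W_A$ be its pointwise stabilizer and let $A^\flat$ be the flat given by $X=W_A$. The operation $A\mapsto A^\flat$ preserves inclusions and commutes with the action of $W$. If $A$ is divisible, then $A\le A^\flat$.

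Let $p^e$ be the exponent of $S/T$. For $P\le S$, let $P^{[e]}\le T$ be generated by the $p^e$-th powers in $P$, and set $P^\bullet=P\cdot(P^{[e]})^\flat$. If $P=P^\bullet$, then $T_P=(P^{[e]})^\flat$ is a flat.

\begin{prop}\label{fusion}
\emph{(\cite[Lemmas 2.4, 2.5, 3.2 and Theorem 3.6]{BLO}).}
\begin{enumerate}[(i)]
\item If $A\le T$, every morphism $A\to T$ in $\F$ is the restriction of an element of $W$, and $wA$ is fully centralized for some $w\in W$.
\item The sets $\Rep_\F(P,Q)=\mathrm{Inn}(Q)\backslash\Hom_\F(P,Q)$ are finite.
\item There are finitely many $S$-conjugacy classes of subgroups with $P=P^\bullet$.
\item Every morphism in $\F$ is a composite of restrictions of automorphisms of $\F$-centric subgroups.
\end{enumerate}
\end{prop}

\subsection{Linking systems and mapping spaces}

We write $\delta:P\to\Aut_\LL(P)$ for the distinguished monomorphisms. Morphisms in $\LL$ are epimorphisms \cite[Corollary 1.8]{JLL}. The space $|\LL|$ is $p$-good, and the full subcategory on the objects with $P=P^\bullet$ has the same homotopy type \cite[Propositions 4.4 and 4.5]{BLO}. A homomorphism $\rho:D\to S$ induces a map $BD\to B\g=|\LL|\pc$, which we also call $\rho$.

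\begin{thm}\label{rep}
\emph{(\cite[Theorem 6.3]{BLO}).} Let $D$ be discrete $p$-toral. Every map $BD\to B\g$ is homotopic to one induced by a homomorphism $\rho:D\to S$. Two homomorphisms $\rho_1,\rho_2$ induce homotopic maps if and only if $\rho_2=\chi\rho_1$ for some $\chi\in\Hom_\F(\rho_1(D),S)$.
\end{thm}

By Proposition \ref{fusion} (i), two homomorphisms into $T$ therefore induce homotopic maps exactly when they differ by an element of $W$.

Let $A\le S$ be abelian and fully centralized. The centralizer $C_\F(A)$ is a saturated fusion system over $C_S(A)$ \cite[Theorem 2.3]{BLO2}. Its linking system $C_\LL(A)$ is the subcategory of $\LL$ whose objects are the $C_\F(A)$-centric subgroups and whose morphisms are those inducing the identity on $A$.

\begin{thm}\label{centralizer}
\emph{(\cite[Theorem 4]{Go2}).} Let $D$ be discrete $p$-toral and let $\rho:D\to S$ have image $A$ as above. The functor $C_\LL(A)\times\B D\to\LL$ given by $(\varphi,x)\mapsto\varphi\circ\delta(\rho(x))$ induces an equivalence
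$$|C_\LL(A)|\pc\simeq\Map(BD,B\g)_\rho.$$
\end{thm}

Here $\B D$ is the group $D$ regarded as a category with one object.

\subsection{Extensions of categories}

Let $\pi:\E\to\C$ be a functor which is the identity on objects. We call it an \emph{extension with kernel $K$} if there are subgroups $K(Q)\le\Aut_\E(Q)$ that act freely by composition on each $\Mor_\E(P,Q)$, with $\pi$ as orbit map. If $\varphi$ lifts $\alpha:P\to Q$, the rule $\varphi k=\alpha_*(k)\varphi$ defines a homomorphism $\alpha_*:K(P)\to K(Q)$, unique up to conjugacy.

For a space $Y$ and a family of classes $\xi_Q\in[BK(Q),Y]$, let $\Map(|\E|,Y)_\xi$ be the space of maps restricting to these classes. It is empty unless $\xi$ is \emph{compatible}, that is, $\xi_Q\circ B\alpha_*=\xi_P$ for all $\alpha:P\to Q$.

\begin{lmm}\label{decomp}
Let $\pi:\E\to\C$ be an extension with kernel $K$.
\begin{enumerate}[(i)]
\item The inclusion $\B K(Q)\to\pi{\downarrow}Q$ has a left adjoint, and
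$$\Map(|\E|,Y)\simeq\holim_{Q\in\C^\op}\Map(|\pi{\downarrow}Q|,Y).$$
\item Let $\Phi:\E_1\to\E$ be a functor over $\C$ from an extension with kernel $K_1$, and let $\xi$ be compatible. Suppose that
$$\Map(BK(Q),Y)_{\xi_Q}\to\Map(BK_1(Q),Y)_{\Phi^*\xi_Q}$$
is an equivalence for each $Q$. Then $\Map(|\E|,Y)_\xi\to\Map(|\E_1|,Y)_{\Phi^*\xi}$ is an equivalence.
\end{enumerate}
\end{lmm}

\begin{proof}
The morphisms from $(P,\alpha)$ to $(Q,\mathrm{id})$ in $\pi{\downarrow}Q$ are the lifts of $\alpha$. They form a free transitive $K(Q)$-set, so any one of them is a universal arrow. This gives the adjoint, and hence $|\pi{\downarrow}Q|\simeq BK(Q)$, with $\alpha$ acting as $B\alpha_*$. As for any functor, $|\E|$ is the homotopy colimit of the spaces $|\pi{\downarrow}Q|$, naturally for functors over $\C$. This proves (i). The spaces in (ii) are the homotopy limits of the subdiagrams formed by the indicated components, so (ii) follows.
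\end{proof}

\section{Finite subcategories and enlarged tori}

\subsection{The finite subcategories}\label{finite}

Let $\LL_\infty\subseteq\LL$ be a full subcategory with one object in each $\F$-conjugacy class of $\F$-centric subgroups with $P=P^\bullet$. It has finitely many objects, $S$ is one of them, and $|\LL_\infty|\pc\simeq B\g$.

Since morphisms are epimorphisms, $Q$ acts freely on $\Mor_\LL(P,Q)$. The orbit set is $\Rep_\F(P,Q)$. Dividing by $Q$, or only by $T_Q$, we obtain extensions
$$\LL_\infty\to\OO\qquad\text{and}\qquad\LL_\infty\to\C$$
of finite categories. The kernel of the second is a functor $T_\bullet:P\mapsto T_P$ from $\C$ to abelian groups. Each morphism of $\C$ acts as the restriction of an element of $W$. For each $P$ there is a morphism $P\to S$ that acts as the inclusion $T_P\le T$.

Choose a lift $\tilde\alpha$ in $\LL_\infty$ of each morphism $\alpha$ of $\C$, with identities lifted to identities. Define $\kappa$ by
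$$\tilde\beta\circ\tilde\alpha=\delta(\kappa(\beta,\alpha))\circ\widetilde{\beta\alpha}.$$
This is a normalized $2$-cocycle with values in $T_\bullet$. It takes finitely many values, so we can fix $n\ge1$ with $p^n\kappa=0$. \emph{This integer depends only on $\g$.}

\begin{defi}
Let $Z$ be a functor from $\C$ to abelian groups and let $u:T_\bullet[p^n]\to Z$ be a natural transformation. The category $\E(Z,u)$ has the objects of $\C$. Its morphisms $P\to Q$ are the pairs $(a,\alpha)$ with $a\in Z(Q)$ and $\alpha\in\Mor_\C(P,Q)$, and
$$(b,\beta)\circ(a,\alpha)=\bigl(b+Z(\beta)a+u\kappa(\beta,\alpha),\ \beta\alpha\bigr).$$
\end{defi}

This is an extension of $\C$ with kernel $Z$. A natural transformation $v:Z\to Z_1$ induces a functor $\E(Z,u)\to\E(Z_1,vu)$ over $\C$.

Writing $(t,\alpha)$ for $\delta(t)\tilde\alpha$ identifies $\LL_\infty$ with $\E(T_\bullet,\mathrm{incl})$. It is the union of the finite subcategories
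$$\LL_j=\E(T_\bullet[p^j],\mathrm{incl}),\qquad j\ge n.$$
The automorphism $(t,\alpha)\mapsto((1+p^j)t,\alpha)$ of $\LL_\infty$ has $\LL_j$ as its fixed subcategory. It is the restriction of an unstable Adams operation as in \cite{JLL,LL}. Thus the $\LL_j$ play the part of the fixed point categories of \cite{Go1}.

\subsection{Centralizers of toral subgroups}

\begin{lmm}\label{flat}
Let $D$ be an abelian discrete $p$-toral group, and let $\rho:D\to T'$ have image $A$. If $A\le A^\flat$, then $\rho$ induces an equivalence
$$\Map(BA^\flat,B\g')_{\mathrm{incl}}\to\Map(BD,B\g')_\rho.$$
\end{lmm}

\begin{proof}
After composing $\rho$ with an element of $W'$, we can assume that $A$ is fully centralized. The groups $A$ and $A^\flat$ have the same pointwise stabilizer in $W'$. Since $S'$ acts on $T'$ through $W'$, we have $C_{S'}(wA)=C_{S'}(wA^\flat)$ for all $w\in W'$. The $\F'$-conjugates of $A^\flat$ are divisible, so they lie in $T'$ and have the form $wA^\flat$. Hence $A^\flat$ is fully centralized too.

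We claim that the inclusion $C_{\F'}(A^\flat)\subseteq C_{\F'}(A)$ is an equality. By Proposition \ref{fusion} (iv), it is enough to consider an automorphism $\varphi$ in $C_{\F'}(A)$ of a $C_{\F'}(A)$-centric subgroup. Such a subgroup contains the center of $C_{S'}(A)$, and hence contains $A^\flat$. The divisible group $\varphi(A^\flat)$ lies in $T'$, so $\varphi$ agrees on $A^\flat$ with some $w\in W'$. This $w$ fixes $A$ pointwise, and therefore fixes $A^\flat$ pointwise. The claim follows.

The same argument applies to any morphism between centric subgroups, so $C_{\LL'}(A^\flat)=C_{\LL'}(A)$ as subcategories of $\LL'$. Theorem \ref{centralizer} identifies both mapping spaces with the completed nerve of this category. By the formula given there, the two identifications commute with the map induced by $\rho$.
\end{proof}

\subsection{Enlarging the tori}

Let $n\le j\le\infty$ and let $\rho:T[p^j]\to T'$ be a homomorphism. Write $M_j(\rho)$ for the space of maps $|\LL_j|\to B\g'$ whose restriction to $BT[p^j]$, at the object $S$, is homotopic to $\rho$. Using the morphisms $P\to S$, we see that
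$$M_j(\rho)=\Map(|\LL_j|,B\g')_\xi,\qquad\text{where }\xi_P=[\rho|_{T_P[p^j]}].$$
Thus $\theta:T\to T'$ is realizable if and only if $M_\infty(\theta)\neq\emptyset$, and $M_\infty(\theta)$ is equivalent to the space of maps $B\g\to B\g'$ lying over $\theta$.

\begin{defi}
We call $\rho$ \emph{compatible} if for each $\alpha:P\to Q$ in $\C$ there is $w'\in W'$ with $\rho\alpha=w'\rho$ on $T_P[p^j]$. We call it \emph{tame} if each group $A_P=\rho(T_P[p^j])$ is contained in $A_P^\flat$.

Let $R(\rho)$ be the set of triples $(U,w,w')$, with $U$ a flat of $T$, $w\in W$ and $w'\in W'$, such that $\rho w=w'\rho$ on $U[p^j]$. Finally, set
$$V(\rho)=\{\theta\in\Hom(T,T')\mid R(\theta)\supseteq R(\rho)\}.$$
\end{defi}

By Theorem \ref{rep}, $\rho$ is compatible exactly when $\xi$ is. In particular it is compatible whenever $M_j(\rho)\ne\emptyset$. For $j=\infty$ the groups $A_P$ are divisible, so every $\rho$ is tame. The set $V(\rho)$ is a submodule of the finitely generated free $\Z_p$-module $\Hom(T,T')$, and the quotient is torsion free.

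\begin{prop}\label{pushout}
Let $\rho:T[p^j]\to T'$ be compatible and tame. There are a functor $\Phi:\LL_j\to\E$ and a union of components $M\subseteq\Map(|\E|,B\g')$ such that the following hold.
\begin{enumerate}[(i)]
\item $\Phi^*:M\to M_j(\rho)$ is an equivalence.
\item Let $n\le i\le j$, and let $\theta\in V(\rho)$ agree with $\rho$ on $T[p^i]$. Then there is a functor $\Phi_\theta:\LL_\infty\to\E$ which agrees with $\Phi$ on $\LL_i$ and satisfies $\Phi_\theta^*(M)\subseteq M_\infty(\theta)$.
\item If in addition $R(\theta)=R(\rho)$, then $\Phi_\theta^*:M\to M_\infty(\theta)$ is an equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
Set $Z(P)=A_P^\flat\le T'$. Given $\alpha:P\to Q$, choose $w'$ with $\rho\alpha=w'\rho$ on $T_P[p^j]$. Then $w'A_P\le A_Q$, and so $w'Z(P)\le Z(Q)$. Two choices of $w'$ differ by an element of $W'_{A_P}$, which fixes $Z(P)$ pointwise. Hence $Z(\alpha)=w'|_{Z(P)}$ is well defined, and $Z$ is a functor.

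As $\rho$ is tame, it defines a natural transformation $T_\bullet[p^j]\to Z$. Let $u$ be its restriction to $T_\bullet[p^n]$, let $\E=\E(Z,u)$, and let $\Phi$ be the induced functor. The inclusions $Z(P)\le T'$ form a compatible family $\eta$, because each $Z(\alpha)$ is a morphism in $\F'$. Set $M=\Map(|\E|,B\g')_\eta$. Then (i) follows from Lemmas \ref{flat} and \ref{decomp} (ii).

Let $\theta$ be as in (ii). If $w'$ fixes $A_P$ pointwise, then $(T_P,1,w')\in R(\rho)$, so $w'$ fixes $\theta(T_P)$ pointwise. Since $\theta(T_P)$ is divisible, it lies in $Z(P)$. Next, let $\alpha:P\to Q$ act as the restriction of $w\in W$, and choose $w'$ as above. Then $(T_P,w,w')\in R(\rho)$, so $\theta\alpha=Z(\alpha)\theta$ on $T_P$.

Thus $\theta$ is a natural transformation $T_\bullet\to Z$. Its restriction to $T_\bullet[p^n]$ is $u$, so it induces a functor $\Phi_\theta$ into the \emph{same} category $\E$. This functor agrees with $\Phi$ on $\LL_i$, and it pulls $\eta$ back to the family of restrictions of $\theta$. This proves (ii).

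If $R(\theta)=R(\rho)$, then $\theta(T_P)$ and $A_P$ have the same pointwise stabilizer, so $\theta(T_P)^\flat=Z(P)$. Now (iii) follows in the same way as (i).
\end{proof}

\section{Families of maps}

\subsection{Deformations of a map}

\begin{thm}\label{deform}
Let $\g$ and $\g'$ be $p$-local compact groups, and let $n$ be the integer attached to $\g$ in \S\ref{finite}.
\begin{enumerate}[(i)]
\item If $\theta:T\to T'$ is realizable, then so is every element of $\theta+p^nV(\theta)$.
\item The realizable homomorphisms form a finite union of cosets of submodules of $\Hom(T,T')$.
\item The homotopy type of $M_\infty(\theta)$ depends only on $R(\theta)$ and on $\theta|_{T[p^n]}$. In particular, only finitely many homotopy types occur.
\end{enumerate}
\end{thm}

\begin{proof}
A realizable $\theta$ is compatible and tame, so Proposition \ref{pushout} applies with $j=\infty$ and $\rho=\theta$. It gives $M\ne\emptyset$. Any $\theta_1\in\theta+p^nV(\theta)$ lies in $V(\theta)$ and agrees with $\theta$ on $T[p^n]$. Hence $M$ maps to $M_\infty(\theta_1)$, and (i) follows.

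By (i), the realizable set is a union of cosets of $p^nV$ in $V$, for modules of the form $V=V(\theta)$. There are finitely many such $V$, and each $V/p^nV$ is finite. This proves (ii).

Compatibility of $\theta$ depends only on $R(\theta)$, and $M_\infty(\theta)$ is empty when it fails. When it holds, (iii) follows from parts (i) and (iii) of the proposition.
\end{proof}

\begin{rmk}
Take $\g'=\g$ and $\theta=\mathrm{id}$. An endomorphism of $T$ that commutes with $W$ preserves every flat, and it follows that $V(\mathrm{id})=\End_W(T)$. So every element of $1+p^n\End_W(T)$ is realized by a self-map of $B\g$. The scalars among these give the unstable Adams operations.
\end{rmk}

\subsection{Maps defined on the finite subcategories}

\begin{thm}\label{lift}
Given $\g$ and $\g'$, there is $c\ge0$ such that, for every finite $i\ge n$, the restriction maps
$$[\,|\LL_{i+c}|,B\g']\longrightarrow[\,|\LL_i|,B\g']\longleftarrow[B\g,B\g']$$
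have the same image.
\end{thm}

\begin{proof}
We first fix some constants. Choose $b\ge1$ such that $p^b$ is a multiple of the $p$-part of $|W'|$. If $X\le W'$ and $t\in(T')^X$, then $|X|t=\sum_{x\in X}xt$ lies in a divisible subgroup of $(T')^X$, namely the image of the norm. So $p^b(T')^X$ lies in the flat given by $X$.

For each set $R$ of triples $(U,w,w')$, consider the linear map
$$\partial_R:\Hom(T,T')\to\bigoplus_{(U,w,w')\in R}\Hom(U,T'),\qquad\theta\mapsto\bigl((\theta w-w'\theta)|_U\bigr).$$
There are finitely many $R$, so some $p^a$ annihilates the torsion in all the cokernels. Let $s$ be the number of objects of $\C$ multiplied by $\lceil\log_2|W'|\rceil$. Let $p^h=|S'/T'|$, and set $c=a+(s+1)b+h$.

The image of the right hand map is clearly contained in that of the left hand map. Conversely, let $f:|\LL_{i+c}|\to B\g'$. By Theorem \ref{rep}, its restriction to $BT[p^{i+c}]$ is induced by a homomorphism $\rho:T[p^{i+c}]\to S'$. For $n\le j\le i+c-h$, the restriction $\rho_j$ of $\rho$ to $T[p^j]$ takes values in $T'$. It is compatible, since $f$ restricts to a point of $M_j(\rho_j)$.

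\medskip\noindent\textbf{Step 1.} \emph{Some $\rho_j$ with $j\ge i+a$ is tame.}

Write $A_{P,j}=\rho(T_P[p^j])$. For each $P$, the pointwise stabilizer of $A_{P,j}$ decreases with $j$, and so it changes at most $\log_2|W'|$ times. Hence, among the $s+1$ values $j=i+a+kb$ with $0\le k\le s$, there is one for which $A_{P,j}$ and $A_{P,j+b}$ have the same stabilizer $X_P$ for every $P$. For this $j$,
$$A_{P,j}=p^bA_{P,j+b}\le p^b(T')^{X_P}\le A_{P,j}^\flat.$$

\noindent\textbf{Step 2.} \emph{Some $\theta\in V(\rho_j)$ agrees with $\rho$ on $T[p^i]$.}

Let $R=R(\rho_j)$, so that $V(\rho_j)=\ker\partial_R$. Since $T'$ is divisible, $\rho_j$ extends to some $\theta_1:T\to T'$. Each component of $\partial_R\theta_1$ vanishes on the $p^j$-torsion of the divisible group $U$, so $\partial_R\theta_1=p^jy$ for some $y$. The class of $y$ in the cokernel is torsion, and hence $p^ay=\partial_R\theta_2$ for some $\theta_2$. Then $\theta=\theta_1-p^{j-a}\theta_2$ lies in $\ker\partial_R$. It agrees with $\rho$ on $T[p^i]$, because $j-a\ge i$.

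\medskip
Now apply Proposition \ref{pushout} to $\rho_j$. The restriction of $f$ to $|\LL_j|$ is homotopic to $\tilde f\circ|\Phi|$ for some $\tilde f\in M$. The map $\tilde f\circ|\Phi_\theta|$ is defined on $|\LL_\infty|$, hence on $B\g$, and it is homotopic to $f$ on $|\LL_i|$.
\end{proof}

\section{Maps between classifying spaces of compact Lie groups}

In this section $G$ and $H$ are compact connected Lie groups, with notation as in the introduction. At each prime $p$ they give $p$-local compact groups with classifying spaces $BG\pc$ and $BH\pc$ \cite[Theorem 9.10]{BLO}. The group $T$ is the $p$-power torsion of $\TT$, the map $BT\to B\TT$ is a mod $p$ equivalence, and $\Aut_\F(T)$ is the Weyl group.

For $\theta:\TT\to\TT'$, let $\theta_p:T\to T'$ be its restriction. The flats of $T$ are the $p$-power torsion subgroups of the flats of $\TT$, and are dense in them. So $\theta$ and $\theta_p$ have the same relations.

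\subsection{The set of realizable homomorphisms}

The next lemma is the standard reduction to one prime at a time, as in \cite[\S3]{JMO1}.

\begin{lmm}\label{local}
A homomorphism $\theta:\TT\to\TT'$ is realizable if and only if it is admissible and $\theta_p$ is realizable for every prime $p$ dividing $|W|$.
\end{lmm}

\begin{proof}
The conditions are necessary by $p$-completion and Theorem \ref{rep}. Suppose that they hold.

If $p$ does not divide $|W|$, then $S=T$ and $\C=\B W$. By Lemma \ref{decomp}, $M_\infty(\theta_p)$ is the space of homotopy fixed points of $W$ on
$$\Map(BT,BH\pc)_{\theta_p}\simeq BC_H(\theta(\TT))\pc,$$
where the equivalence is \cite[Theorem 3.2]{JMO1}. This space is simply connected, since centralizers of tori are connected. Its homotopy groups are $\Z_p$-modules, so the obstruction groups vanish and $\theta_p$ is realizable.

We thus have maps $f_p:BG\to BH\pc$ extending $B\theta$ for all $p$. By admissibility we also have $f_\Q:BG\to BH_\Q$ extending $B\theta$. Here we use that $BH_\Q$ is a product of even Eilenberg--MacLane spaces, and that $H^*(BG;A)=H^*(B\TT;A)^W$ for every $\Q$-algebra $A$.

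Take $A=\Q\otimes\widehat\Z$. The two resulting maps $BG\to(\prod_pBH\pc)_\Q$ are homotopic, because they are homotopic on $B\TT$. The arithmetic square gives $f:BG\to BH$. Finally $H^*(B\TT;A)$ vanishes in odd degrees, so a map $B\TT\to BH$ is determined by its completions and its rationalization. Hence $f$ extends $B\theta$.
\end{proof}

\begin{thm}\label{cosets}
Let $N=\prod p^{n(p)}$, where $p$ runs over the primes dividing $|W|$ and $n(p)$ is the integer of \S\ref{finite} for $G$ at $p$. If $\theta$ is realizable, then so is every element of $\theta+NV(\theta)$. The realizable homomorphisms form a finite union of such cosets.
\end{thm}

\begin{proof}
Let $\theta'\in\theta+NV(\theta)$. It satisfies the relations of $\theta$ on the flat $\TT$, so it is admissible. For $p$ dividing $|W|$ we have $\theta'_p\in\theta_p+p^{n(p)}V(\theta_p)$. Now apply Theorem \ref{deform} and Lemma \ref{local}. There are finitely many lattices $V=V(\theta)$, and each $V/NV$ is finite.
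\end{proof}

\subsection{Deciding realizability}

Fix $G$ and a prime $p$. By \cite[\S5]{BLO} the orbit category $\OO$ has bounded limits at $p$. This means that there is $d\ge2$ such that $\varprojlim^k$ vanishes for $k>d$ on all functors from $\OO^\op$ to $\Z_{(p)}$-modules.

The \emph{table} of $G$ consists of $W$ and its flats, together with the following data for each $p$ dividing $|W|$: the functor $\C\to\OO$, the functor $T_\bullet$, the cocycle $\kappa$, and the integers $n$ and $d$. This is a finite amount of data, and the categories $\LL_j$ can be written down from it.

We use the term \emph{diagram} for a functor on $\OO^\op$. A map is \emph{$d$-connected} if it is bijective on $\pi_k$ for $k<d$ and surjective on $\pi_d$. For a diagram $Y$ of Kan complexes, a point of $\holim Y$ is a natural map to $Y$ from the standard free diagram of nerves of overcategories \cite[Chapter XI]{BK}. A \emph{$k$-section} is such a map defined on the $k$-skeleton. It consists of finitely many simplices, one for each chain of at most $k$ morphisms of $\OO$, subject to finitely many face and degeneracy identities.

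\begin{lmm}\label{sections}
Let $Y$ be a diagram of connected Kan complexes whose groups $\pi_k$ are $\Z_{(p)}$-modules for $k\ge2$. Then $\holim Y\ne\emptyset$ if and only if $Y$ has a $d$-section. This property is invariant under objectwise $d$-connected maps between such diagrams.
\end{lmm}

\begin{proof}
Given a $k$-section with $k\ge2$, the groups $\pi_kY(P)$ form a diagram. The obstruction to extending the underlying $(k-1)$-section to a $(k+1)$-section lies in $\varprojlim^{k+1}$ of this diagram \cite{Wo}. This group vanishes for $k\ge d$, and the first claim follows by induction. For the second, a map from a free diagram of dimension $d$ lifts up to homotopy along a $d$-connected map.
\end{proof}

\begin{prop}\label{padic}
Let $Y$ be a diagram of finite connected simplicial sets whose fundamental groups are finite $p$-groups. One can decide from $Y$ whether $\holim Y\pc$ is empty.
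\end{prop}

\begin{proof}
We replace $Y\pc$ by a diagram whose $d$-sections are the solutions of polynomial equations over $\Z_p$.

\medskip\noindent\textbf{Step 1.} \emph{A nilpotent model.}

Let $X$ be one of the values of $Y$, and let $\Gamma$ be its loop groupoid \cite{DwK}. This is a simplicial groupoid, free on a finite graph in each degree, and there is a natural weak equivalence $X\to\overline W\Gamma$. Let $K$ be the kernel of the map from $\Gamma$ to the fundamental groupoid of $X$, which is finite. Each vertex group of $K$ is a loop group of the universal cover of $X$. So it is a connected free simplicial group, finitely generated in each degree.

By Curtis's theorem \cite{Cu}, the lower central series of such a group satisfies $\pi_k(\gamma_rK)=0$ for $k<\log_2r$. Take $r=2^{d+1}$, and let $\widehat\Gamma$ be obtained from $\Gamma/\gamma_rK$ by pro-$p$ completion of the vertex groups in each degree. As $\pi_1X$ is a finite $p$-group, these completions are extensions of $\pi_1X$ by the completions of the free nilpotent groups $K_k/\gamma_rK_k$.

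On the lower central quotients of $K/\gamma_rK$, completion is the tensor product with $\Z_p$. By the five lemma, it therefore tensors the homotopy groups of $K/\gamma_rK$ with $\Z_p$. It follows that the Kan complex $\overline W\widehat\Gamma$ has fundamental group $\pi_1X$, that its higher homotopy groups are finitely generated $\Z_p$-modules, and that
$$\pi_k\overline W\widehat\Gamma=\pi_kX\otimes\Z_p\qquad\text{for }2\le k\le d.$$
The fibre lemma \cite[II.5.1]{BK} shows that $\overline W\widehat\Gamma$ is $p$-complete and that $X\pc$ has these same homotopy groups in degrees at most $d$. So we have natural $d$-connected maps
$$X\pc\to(\overline W\widehat\Gamma)\pc\leftarrow\overline W\widehat\Gamma.$$
By Lemma \ref{sections}, it suffices to decide whether the diagram $\overline W\widehat\Gamma$ has a $d$-section.

\medskip\noindent\textbf{Step 2.} \emph{The equations.}

The fundamental groupoid is computable by coset enumeration, and a basis of each $K_k$ is computable by Schreier's method. Choose a lift to $\Gamma_k$ of each morphism of the fundamental groupoid. A morphism of $\widehat\Gamma_k$ is then specified by a morphism of that finite groupoid and a tuple of Mal'cev coordinates in $\Z_p$.

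In these coordinates, products and powers in the completed free nilpotent groups are given by computable polynomials with rational coefficients \cite{Ha}. A homomorphism between them is given by such polynomials as well, once the images of the generators are known. Hence the same holds for composition in $\widehat\Gamma_k$, for its face and degeneracy functors, and for the functors induced by morphisms of $\OO$.

A $k$-simplex of $\overline W\widehat\Gamma$ is a string of $k$ morphisms, and the simplicial operators are built from the operations just listed. So a $d$-section exists if and only if one of finitely many computable systems of polynomial equations has a solution in $\Z_p$. This is decidable by the theorem of Ax and Kochen \cite{AK}.
\end{proof}

We also need finite models for some diagrams of Lie theoretic origin. All semialgebraic sets and maps below are defined over the real algebraic numbers. First order statements about them are decidable, and they can be triangulated effectively \cite{BPR}.

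\begin{lmm}\label{models}
Let $X$ be a functor from a finite category $J$ to compact semialgebraic sets. One can compute a functor $X'$ from $J$ to finite simplicial sets, together with a natural semialgebraic map $|X'|\to X$ which is objectwise $d$-connected.
\end{lmm}

\begin{proof}
We first show that such a pair exists. Suppose that $|X'|\to X$ is objectwise $(k-1)$-connected. A $(k-1)$-connected map of finite complexes can be made $k$-connected by attaching finitely many $k$-cells to its source \cite{Wa}. Do this at each object $x$, attaching $\Mor_J(x,-)\times D^k$ for each cell. The additional $k$-cells that appear at the various objects are finite in number, and they do not destroy $k$-connectedness. The cells can be taken to be subdivided simplices with simplicial attaching maps, and their maps to $X$ can be taken semialgebraic \cite[Chapter III]{DK}. Existence follows by induction on $k$, starting from the empty functor.

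The candidates for $X'$ and for the map can be enumerated. For each candidate and each object, triangulation and simplicial approximation turn the map into an inclusion of finite complexes. This inclusion is $d$-connected if and only if some piecewise linear homotopy, fixed on the subcomplex, moves the $d$-skeleton into the subcomplex. We search through the candidates and these homotopies simultaneously. The search stops because a solution exists.
\end{proof}

The input $H$ is given as a subgroup of a unitary group defined by polynomial equations, together with a parametrized maximal torus and the Weyl group as a list of integer matrices.

\begin{thm}\label{algorithm}
Fix $G$. There is an algorithm which, given $H$, computes a finite list of cosets whose union is the set of realizable homomorphisms $\TT\to\TT'$.
\end{thm}

\begin{proof}
We reduce to a single homomorphism and a single prime, and then to Proposition \ref{padic}.

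\medskip\noindent\textbf{Step 1.} \emph{Reduction to one homomorphism.}

For each set $R$ of triples $(U,w,w')$, compute the lattice $V_R$ of homomorphisms satisfying the corresponding relations. In each coset of $NV_R$ in $V_R$, find an element $\theta$ that lies in no $V_{R_1}$ of smaller rank than $V_R$. One exists, since the coset is not covered by finitely many lattices of smaller rank.

The lattice $V(\theta)\le V_R$ has full rank and torsion free quotient, so it equals $V_R$. By Theorem \ref{cosets}, the realizable set is the union of those cosets whose chosen element is realizable. By Lemma \ref{local}, it remains to decide whether $\theta_p$ is realizable, for $\theta$ admissible and $p$ dividing $|W|$.

\medskip\noindent\textbf{Step 2.} \emph{Reduction to a finite category.}

Find a finite $j\ge n$ such that $\rho=\theta|_{T[p^j]}$ satisfies $R(\rho)=R(\theta_p)$. This holds for all large $j$. The homomorphism $\rho$ is compatible because $\theta$ is admissible. It is tame because
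$$A_P\le\theta(T_P)\le\theta(T_P)^\flat=A_P^\flat.$$
Proposition \ref{pushout} gives $M_\infty(\theta_p)\simeq M_j(\rho)$.

The functor $\pi:\LL_j\to\OO$ is an extension. Its kernel at $P$ is the finite $p$-group $P_j=\delta(P)\cap\Aut_{\LL_j}(P)$, which is an extension of $P/T_P$ by $T_P[p^j]$. Let $\D_P$ be the finite category $\pi{\downarrow}P$. By Lemma \ref{decomp},
$$\Map(|\LL_j|,BH\pc)\simeq\holim_{P\in\OO^\op}\Map(|\D_P|,BH\pc).$$

\noindent\textbf{Step 3.} \emph{A semialgebraic diagram.}

Let $\Fun(\D_P,H)$ be the topological groupoid of functors $\D_P\to\B H$ and natural transformations. Let $Y(P)$ be its classifying space. Then $Y$ is a diagram, and evaluation gives a natural map $Y(P)\to\Map(|\D_P|,BH\pc)$.

The adjunction in Lemma \ref{decomp} makes $\Fun(\D_P,H)$ equivalent to $\Fun(\B P_j,H)$. Hence
$$Y(P)\simeq\coprod_\sigma BC_H(\sigma),$$
where $\sigma$ runs over the conjugacy classes of homomorphisms $P_j\to H$. The groups $\pi_0C_H(\sigma)$ are finite $p$-groups \cite[Proposition A.4]{JMO1}. By the theorem of Dwyer and Zabrodsky \cite{DZ}, in the form of \cite[Theorem 3.2]{JMO1}, evaluation induces an equivalence $Y(P)\pc\simeq\Map(|\D_P|,BH\pc)$.

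The space $X_k(P)$ of $k$-simplices in the nerve of $\Fun(\D_P,H)$ is a compact real algebraic set. The face maps and the maps induced by $\OO$ are polynomial. Let $\Delta_d$ be the category of the ordered sets $[0],\dots,[d]$ and injective monotone maps. Apply Lemma \ref{models} to $X$, as a functor on $(\OO\times\Delta_d)^\op$, and take the homotopy colimit of the result over $\Delta_d^\op$.

This produces a computable diagram $Y'$ of finite simplicial sets, with a natural map $|Y'|\to Y$. The map is $d$-connected. Indeed, homotopy colimits preserve $d$-connected maps, and the homotopy colimit of $X_\bullet(P)$ over $\Delta_d^\op$ is the $d$-th stage of the fat realization of the nerve. Since $d\ge2$, the map is bijective on components and on fundamental groups.

\medskip\noindent\textbf{Step 4.} \emph{Conclusion.}

Compute the finite set $\varprojlim_{\OO^\op}\pi_0Y'$. Each of its elements selects a subdiagram of connected simplicial sets. A vertex of that subdiagram at $S$ gives an explicit homomorphism $\sigma:S_j\to H$. Keep the subdiagrams for which $\sigma|_{T[p^j]}$ is conjugate in $H$ to $\rho$; this is a first order condition.

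By Steps 2 and 3 and Lemma \ref{sections}, $M_j(\rho)$ is nonempty if and only if the $p$-completion of one of these subdiagrams has nonempty homotopy limit. Proposition \ref{padic} decides this.
\end{proof}

\subsection{The unitary groups $U(k)$}

For $H=U(k)$, a homomorphism $\theta$ is a list of weights $\lambda_1,\dots,\lambda_k$ of $G$. It is realizable exactly when it is the list of Chern roots of a complex vector bundle over $BG$. So Theorem \ref{algorithm} gives the last assertion of Theorem \ref{B}. Theorem \ref{cosets} takes the following form, with $N$ independent of $k$.

\begin{cor}
Let $\lambda_1,\dots,\lambda_k$ be the Chern roots of a complex vector bundle over $BG$, for instance the weights of a representation. Let $\mu_1,\dots,\mu_k$ be weights such that
\begin{enumerate}[(i)]
\item $\mu_a\equiv\lambda_a$ modulo $N$ for all $a$; and
\item whenever $\lambda_aw=\lambda_b$ on a flat $U$, for some $w\in W$, also $\mu_aw=\mu_b$ on $U$.
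\end{enumerate}
Then $\mu_1,\dots,\mu_k$ are the Chern roots of a complex vector bundle over $BG$.
\end{cor}

\begin{proof}
The group $W'$ permutes the coordinates, so (ii) gives $\mu\in V(\lambda)$. The quotient of $\Hom(\TT,\TT')$ by $V(\lambda)$ is torsion free, so (i) gives $\mu-\lambda\in NV(\lambda)$.
\end{proof}

\end{document}
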